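\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\title{\textbf{Finitary Bernoulli codings of rational maps\\ and of limit spaces of self-similar groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\xmo}{X^{-\omega}}
\newcommand{\xo}{X^\omega}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pk}{\mathbb{P}^k}
\newcommand{\lims}{\mathscr{J}_G}
\newcommand{\si}{\mathsf{s}}
\newcommand{\muls}{\mathsf{m}}
\newcommand{\nucl}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\sep}{\operatorname{sep}}

\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
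\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a rational function of degree $d\geq 2$. D.~Heicklen and C.~Hoffman proved that $f$,
with its measure of maximal entropy, is measurably isomorphic to the one-sided Bernoulli
$d$-shift. We show that the isomorphism can be taken to be the itinerary map of $d$ open
semialgebraic sets, and that it is finitary: it is a homeomorphism between dense $G_\delta$ sets
of full measure. Thus the degree is a complete invariant of almost topological conjugacy of
rational functions. A semialgebraic Bernoulli generator is also constructed for every holomorphic
endomorphism of $\mathbb{P}^k$ of degree at least two. For contracting self-similar groups we
prove that the limit dynamical system is always a continuous, almost everywhere one-to-one factor
of the full shift, and that the open set condition can always be achieved for an iterate.
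\end{abstract}

\section{Introduction}

Let $f$ be a rational function of degree $d\geq 2$ with Julia set $J$, and let $\mu$ be its measure
of maximal entropy. If we cut the sphere along a tree through the critical values, then $f$ splits
into $d$ invertible branches. The itinerary of a $\mu$-random point with respect to their domains
is a sequence of independent uniformly distributed letters. For $z\mapsto z^d$ this sequence is
the expansion of the angle in base $d$, and it determines the point. In general there is no reason
for the itinerary to determine the point. In this paper we show that it always does after finitely
many further cuts.

A.~Freire, A.~Lopes and R.~Ma\~n\'e \cite{FLM}, and M.~Lyubich \cite{Lyu}, constructed the measure
$\mu$ and conjectured that $(J,f,\mu)$ is isomorphic to the one-sided Bernoulli $d$-shift.
Ma\~n\'e \cite{Mane} proved this for an iterate of $f$. The conjecture was established by
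D.~Heicklen and C.~Hoffman \cite{HH} with the help of the isomorphism theory of C.~Hoffman and
D.~Rudolph \cite{HR}. As in Ornstein's theory, the isomorphism comes from an infinite
approximation procedure, which guarantees only its measurability. The geometric coding trees
\cite{Prz} give explicit maps from the shift to the Julia set, but these maps need not be almost
everywhere injective (see \cite{Kam}). For holomorphic endomorphisms of $\Pk$, J.-Y.~Briend
\cite{Bri} proved that the natural extension is Bernoulli, and C.~Dupont \cite{Dup} used coding
trees to represent the endomorphism as a factor of the one-sided shift.

The situation is similar for the limit dynamical systems $(\lims,\si)$ of contracting self-similar
groups \cite{Nek}. I.~Bondarenko and R.~Kravchenko \cite{BK} introduced the self-similar measure
$\muls$ on $\lims$ and deduced from \cite{HR} that $(\lims,\si,\muls)$ is one-sided Bernoulli. They
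also showed that the tile of the action has measure one exactly under the open set condition, and
asked when an action with this property can be chosen. This is not always possible, even for the
group $\Z^4$ (see \cite{LW}).

In Section~\ref{sec_sync} we consider an abstract $d$-to-one map together with a labeling of the
preimages of every point by $d$ letters. We prove that if the labeled inverse branches contract one
suitable set with positive probability, then a single local change of the labeling makes the
itinerary map an isomorphism. The change takes place only just after a long marker word has been
read, and it steers the points into the contracted set. Markers and synchronizing words are
classical tools. They appear in the finitary isomorphism theorem of M.~Keane and M.~Smorodinsky
\cite{KS} and, for one-sided Markov shifts, in the work on road coloring \cite{AGW,AMT}. Here they
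are used without a Markov structure.

The main result is Theorem~\ref{th_main} of Section~\ref{sec_rat}. For every rational function
there are $d$ open semialgebraic sets whose itinerary map is an isomorphism with the Bernoulli
shift. This isomorphism is a homeomorphism between dense $G_\delta$ sets of full measure, and $N$
letters locate a point with exponentially small error outside a set of exponentially small
measure. Nothing is assumed about the critical orbits or the topology of the Julia set. The proof
does not use \cite{HR}, so it is also a new proof of the Heicklen--Hoffman theorem. The same holds
for endomorphisms of $\Pk$ in every dimension, with one reservation: we prove continuity of the
inverse map and the exponential estimate only when the exceptional set does not meet the support
of $\mu$.

In Section~\ref{sec_lim} we show that for limit spaces the map from the shift can be made
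continuous everywhere. The coding uses digits with finite memory. In Section~\ref{sec_appl} we
deduce the almost topological classification of rational functions, and show that the question of
\cite{BK} has a positive answer for all sufficiently high iterates of any contracting action. We do
not characterize the actions for which neither memory nor an iterate is needed.

\section{Synchronization of inverse branches}\label{sec_sync}

Let $X=\{0,\ldots,d-1\}$, $d\geq 2$. We write $X^*$, $\xo$ and $\xmo$ for the sets of finite words,
right-infinite sequences $x_1x_2\ldots$ and left-infinite sequences $\ldots x_2x_1$. The uniform
Bernoulli measure on both spaces of sequences is denoted by $\mu_u$. The \textit{one-sided
Bernoulli $d$-shift} is $(\xmo,\sigma,\mu_u)$, where $\sigma$ erases the last letter. A word
$w_1\ldots w_L$ has \textit{period} $s\geq 1$ if $w_{i+s}=w_i$ for all $i\leq L-s$.

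In this section $Y$ is a Borel subset of a compact metric space, $f:Y\to Y$ is a Borel map under
which every point has exactly $d$ preimages, and $\mu$ is a probability measure on $Y$ such that
\begin{equation}\label{eq_bal}
\int g\,d\mu=\int\frac1d\sum_{f(z)=y}g(z)\,d\mu(y)
\end{equation}
for all Borel functions $g\geq0$. Then $\mu$ is invariant, and the \textit{grand orbit}
$\bigcup_{i,j\geq 0}f^{-j}(f^i(A))$ of a null set $A$ is null.

A \textit{labeling} is a Borel map $\ell:Y\to X$ that is bijective on every fiber of $f$. Let
$\phi_x(y)$ be the preimage of $y$ with label $x$, and put
\[
\phi_{x_1\ldots x_m}=\phi_{x_m}\circ\cdots\circ\phi_{x_1},\qquad T_v=\phi_v(Y),\qquad
\iota(y)=\ldots\ell(f^2(y))\,\ell(f(y))\,\ell(y).
\]
The \textit{tile} $T_v$ consists of the points whose \textit{itinerary} $\iota(y)$ ends with $v$.
By (\ref{eq_bal}) we have $\mu(\phi_v(A))=d^{-|v|}\mu(A)$ for every Borel set $A$. Hence $\iota$ is
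a factor map from $(Y,f,\mu)$ to the Bernoulli shift. For another labeling $\ell'$ we write
$\phi'_v$, $T'_v$ and $\iota'$.

\begin{defi}
Let $\W\subset X^*$ be closed under taking prefixes. Its \textit{exit time} $\tau(\xi)$, for
$\xi\in\xo$, is the length of the shortest prefix of $\xi$ outside $\W$, or $\infty$ if there is no
such prefix. The set $\W$ is \textit{persistent} if $\mu_u(\tau=\infty)>0$ and
$\mu_u(\tau=m)\leq C\lambda^m$ for some $C>0$, $\lambda\in(0,1)$ and all $m$.

A set $B\subset Y$ is \textit{contracted} by the labeling if there are a persistent set $\W$ and
constants $C>0$, $\lambda\in(0,1)$ such that $\diam\phi_v(B)\leq C\lambda^{|v|}$ for all $v\in\W$.
\end{defi}

We say that $B$ has \textit{thin boundary} if the set of points within distance $\varepsilon$ of
both $B$ and $Y\setminus B$ has measure $O(\varepsilon)$.

\begin{theor}\label{th_sync}
Suppose that $\mu$ is ergodic and that a labeling $\ell$ contracts a Borel set $B$ with thin
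boundary such that $\sup_n\mu(f^n(B))=1$. Then there is a labeling $\ell'$ with the following
properties.
\begin{enumerate}
\item $\phi'_x(z)=\phi_{\rho_z(x)}(z)$, where the permutation $\rho_z$ of $X$ is a function of the
values of $\ell$ and of the indicator of $B$ at the points $\phi_u(f^j(z))$ with bounded $|u|$
and $j$.
\item The itinerary map $\iota'$ is an isomorphism of $(Y,f,\mu)$ with the Bernoulli $d$-shift.
\item If $f^n(B)=Y$ for some $n$, then there are $C>0$ and $\theta\in(0,1)$ such that for all $N$
\[
d^{-N}\,\bigl|\{v\in X^N:\ \diam T'_v>C\theta^N\}\bigr|\leq C\theta^N .
\]
\end{enumerate}
\end{theor}

\begin{proof}
Fix $n\geq 1$ such that the set $K=f^n(B)$ has measure greater than $7/8$, with $K=Y$ in the
situation of item~3. Note that $\mu(B)>0$. For $y\in K$ let $u(y)=u_1(y)\ldots u_n(y)$ be the
lexicographically first word $u\in X^n$ with $\phi_u(y)\in B$. For $y\notin K$ put $u(y)=0^n$.

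Let $L>2n$ be a large even number. We choose a \textit{marker} $w\in X^L$ such that
\begin{equation}\label{eq_marker}
w\mbox{ has no period }\leq L/2\qquad\mbox{and}\qquad \mu(T_w\cap K)>\tfrac34\,\mu(T_w).
\end{equation}
The first condition fails for at most $2d^{L/2}$ words. By Markov's inequality the second fails for
less than half of the words. So $w$ exists when $L$ is large. Fix a letter $a$ different from the
last letter of $w$.

Call a point $z$ \textit{active of age $j$}, where $0\leq j<n$, if $f^j(z)\in T_w$. Two occurrences
of $w$ in an itinerary are shifted by more than $L/2>n$ positions, so the age is unique. For such a
point let $\rho_z$ be the transposition of the letters $a$ and $u_{j+1}(f^j(z))$, or the identity
if they coincide. For an inactive point let $\rho_z$ be the identity. Define $\ell'$ by
$\phi'_x(z)=\phi_{\rho_z(x)}(z)$. Then item~1 holds, and
\begin{equation}\label{eq_steer}
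\phi'_{a^n}(y)=\phi_{u(y)}(y)\quad\mbox{ for all } y\in T_w.
\end{equation}
Put $S=\{\phi_{u(y)}(y): y\in T_w\cap K\}$. This is a subset of $B$.

\begin{lemma}\label{lem_enter}
If $L$ is large, then the set $E=\{y:\phi'_{wa^n}(y)\in S\}$ has measure greater than $1/2$. If
$K=Y$, then $\phi'_r(Y)\subset S$ for the word $r=a^{n+L}wa^n$.
\end{lemma}
\begin{proof}
A preimage of an inactive point is either inactive or belongs to $T_w$. Therefore
$\phi'_w(y)=\phi_w(y)$ provided that
\begin{equation}\label{eq_clean}
y\mbox{ is inactive}\qquad\mbox{and}\qquad\phi_{w_1\ldots w_j}(y)\notin T_w\ \mbox{ for }\ 0<j<L.
\end{equation}
The active points have measure at most $nd^{-L}$. If $\phi_{w_1\ldots w_j}(y)\in T_w$, then $w$ has
period $L-j$, so $L-j>L/2$, and $y\in T_{w_1\ldots w_{L-j}}$. Hence (\ref{eq_clean}) fails on a set
of measure at most $nd^{-L}+Ld^{-L/2}$, which is less than $1/4$ for large $L$. The first statement
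now follows from (\ref{eq_marker}) and (\ref{eq_steer}).

For the second statement, apply $\phi'_a$ repeatedly to an arbitrary point. While the point is
active its age increases by one at each step, and it becomes inactive after age $n-1$. If $z$ is
inactive, then $\phi'_a(z)=\phi_a(z)$ is not in $T_w$ by the choice of $a$, so it is inactive too.
Thus after $n+L$ steps we reach an inactive point $y\in T_{a^L}$. If
$\phi_{w_1\ldots w_j}(y)\in T_w$ with $0<j<L$, then $w=a^{L-j}w_1\ldots w_j$. This forces $w=a^L$,
which is false. So $y$ satisfies (\ref{eq_clean}), and we conclude by (\ref{eq_steer}).
\end{proof}

The change of labeling creates new discontinuities. The next lemma shows that they do not destroy
the contraction.

\begin{lemma}\label{lem_contr}
If $L$ is large, then the set $S$ is contracted by the labeling $\ell'$.
\end{lemma}
\begin{proof}
Let $\W$ be a persistent set for $B$ with exit time $\tau$. We use the same $C$ and $\lambda$ in
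both parts of the definition. Let $w^0$ be the suffix of $w$ of length $L/2-n$. Let $\W_1$ be the
set of words of $\W$ all of whose prefixes $v$ satisfy the conditions
\begin{itemize}
\item[(i)] if $|v|<L$, then $v$ does not end with $w^0$;
\item[(ii)] if $|v|\geq L$, then the function $u(\cdot)$ is constant on $\phi_v(B)$.
\end{itemize}

Let us check that $\W_1$ is persistent. A random sequence violates (i) with probability at most
$Ld^{n-L/2}$. Suppose that $v\in\W\cap X^m$ and $u(\cdot)$ is not constant on $\phi_v(B)$. Then for
some $u\in X^n$ the set $\phi_{vu}(B)$ meets both $B$ and $Y\setminus B$. The words $vu$ with
$v\in\W$ and $vu\notin\W$ form the proportion $\mu_u(m<\tau\leq m+n)=O(\lambda^m)$ of $X^{m+n}$. If
$vu\in\W$, then all points of $\phi_{vu}(B)$ are within distance $C\lambda^{m}$ of both $B$ and
$Y\setminus B$. The sets $\phi_{vu}(B)$ are disjoint and have measure $d^{-m-n}\mu(B)$. Since $B$
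has thin boundary, these words also form a proportion $O(\lambda^m)$. Thus the words $v$ in
question form a proportion at most $C_1\lambda^m$ of $X^m$, where $C_1$ does not depend on $L$ or
$w$. It follows that $\W_1$ is persistent as soon as
\[
Ld^{n-L/2}+C_1\sum_{m\geq L}\lambda^m<\mu_u(\tau=\infty).
\]

We claim that for $v\in\W_1$ the permutation $\rho_z$ is the same for all $z\in\phi_v(S)$. The
itinerary $\iota(z)$ ends with $wuv$, where $u\in X^n$ may depend on $z$. Suppose that $z$ is
active of age $j$, and put $t=|v|-j$. The corresponding occurrence of $w$ is shifted from the
displayed one by $n+t>0$ positions, so $t>L/2-n$ by (\ref{eq_marker}). Then the prefix $v'$ of $v$
of length $t$ ends with $w^0$, and (i) gives $t\geq L$. Hence this occurrence lies inside $v$, and
all points of $\phi_v(S)$ are active of age $j$. Their images under $f^j$ lie in $\phi_{v'}(B)$,
where $u(\cdot)$ is constant by (ii). The claim is proved.

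Denote this permutation by $\rho_v$, and let $\rho_v$ be the identity for $v\notin\W_1$. The rule
$\Phi(vx)=\Phi(v)\rho_{\Phi(v)}(x)$ defines an automorphism $\Phi$ of the rooted tree $X^*$. By
induction on $|v|$, the maps $\phi'_v$ and $\phi_{\Phi(v)}$ coincide on $S$ whenever
$\Phi(v)\in\W_1$. Since $\Phi$ preserves $\mu_u$, the set $\W'=\Phi^{-1}(\W_1)$ is persistent, and
$\diam\phi'_v(S)\leq C\lambda^{|v|}$ for $v\in\W'$.
\end{proof}

Fix $L$ for which both lemmas hold, and let $\tau'$ be the exit time of $\W'$.

We prove item~2 by looking at the atoms of the conditional measures, as is usual for random
compositions of maps (compare \cite{LeJ}). Let $\mu=\int\mu_\xi\,d\mu_u(\xi)$ be the disintegration
over $\iota'$. By the martingale theorem, for almost every $\xi=\ldots x_2x_1$ the measures
$(\phi'_{x_N\ldots x_1})_*\mu$ converge weakly to $\mu_\xi$ on the ambient compact space. For
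$N\geq L+n$ consider the event that $x_N\ldots x_1=wa^nv$ with $v\in\W'$. Its probability is at
least $d^{-L-n}\mu_u(\tau'=\infty)$. So with positive probability it occurs for infinitely many
$N$. For every such $N$ the measure $(\phi'_{x_N\ldots x_1})_*\mu$ gives mass at least $\mu(E)$ to
the set $\phi'_v(S)$, whose diameter tends to zero. Hence $\mu_\xi$ has an atom of mass at least
$\mu(E)>1/2$, and the set
\[
H=\{y\in Y:\ \mu_{\iota'(y)}(\{y\})>1/2\}
\]
has positive measure. Uniqueness of the disintegration gives $\mu_{\xi x}=(\phi'_x)_*\mu_\xi$ almost
everywhere. The map $\phi'_x$ is injective, so $H$ is $f$-invariant modulo null sets. By ergodicity
$\mu(H)=1$. A probability measure has at most one atom of mass greater than $1/2$, so $\iota'$ is
injective on $H$. This proves item~2.

Suppose now that $K=Y$. Read a random sequence $x_1x_2\ldots$ in successive attempts. An attempt
waits until the word $r$ has been read, and then follows the subsequent letters until they leave
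$\W'$. If they never do, the attempt is successful. Otherwise a new attempt begins with the next
letter. The waiting time $\beta$ has an exponential tail and is independent of the subsequent exit
time $\tau'$. Since $\W'$ is persistent, for small $\varepsilon>0$ we have
\[
\mathbf{E}\,e^{\varepsilon\beta}<\infty\qquad\mbox{and}\qquad
\kappa=\mathbf{E}\bigl(e^{\varepsilon(\beta+\tau')};\,\tau'<\infty\bigr)<1.
\]
Let $M$ be the moment when the word $r$ of the successful attempt is completed. Summing over the
number of failed attempts we get
$\mathbf{E}\,e^{\varepsilon M}\leq\mathbf{E}\,e^{\varepsilon\beta}/(1-\kappa)$. Hence the event
$M>N/2$ has exponentially small probability. If $M\leq N/2$, then by Lemma~\ref{lem_enter} the tile
$T'_{x_1\ldots x_N}$ is contained in $\phi'_{x_{M+1}\ldots x_N}(S)$, which has diameter at most
$C\lambda^{N/2}$. This proves item~3.
\end{proof}

\section{Bernoulli partitions for rational maps}\label{sec_rat}

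Let $f:\Pk\to\Pk$ be a holomorphic map of algebraic degree $\delta\geq2$. Its topological degree is
$d=\delta^k$. Rational functions correspond to $k=1$. Let $\mu$ be the equilibrium measure, which
is the unique measure of maximal entropy. Let $J$ be its support, and let $CV$ be the hypersurface
of critical values. We regard $\Pk$ as the real algebraic set of Hermitian projections of rank one,
with the distance induced from the Euclidean space of Hermitian matrices.

\textbf{The equilibrium measure.} We use the following known facts; see the survey \cite{DS}.
\begin{itemize}
\item[(F1)] The measure $\mu$ is mixing and satisfies (\ref{eq_bal}), the preimages being counted
with multiplicity. Moreover, $f^{-1}(J)=J$.
\item[(F2)] There is a proper algebraic subset $\mathcal{E}\subset\Pk$, the \textit{exceptional
set}, such that the fibers $f^{-n}(y)$ equidistribute to $\mu$ for every $y\notin\mathcal{E}$
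\cite{BD2}. We have $\mu(\mathcal{E})=0$, and $\mathcal{E}\cap J=\emptyset$ if $k=1$.
\item[(F3)] The repelling periodic points that belong to $J$ are dense in $J$ \cite{BD1}.
\item[(F4)] For every quasi-plurisubharmonic function $\psi$ there is $\alpha>0$ such that
$\int e^{-\alpha\psi}d\mu<\infty$ \cite{DNS}. Taking for $\psi$ the logarithm of the norm of an
equation of $CV$, we get $\int\dist(y,CV)^{-\alpha}d\mu(y)<\infty$.
\end{itemize}

\begin{theor}\label{th_main}
There are disjoint open semialgebraic sets $U_0,\ldots,U_{d-1}\subset\Pk$, each mapped by $f$
biholomorphically onto the same set of full measure, whose itinerary map is an isomorphism of
$(\Pk,f,\mu)$ with the one-sided Bernoulli $d$-shift.

If $\mathcal{E}\cap J=\emptyset$, in particular for every rational function, the following also
hold.
\begin{enumerate}
\item The itinerary map is a homeomorphism between completely invariant dense $G_\delta$ subsets of
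$J$ and $\xmo$, both of full measure.
\item There are $C>0$ and $\theta\in(0,1)$ such that for every $N$ all but at most $C\theta^Nd^N$
of the sets $J\cap U_{x_1}\cap f^{-1}(U_{x_2})\cap\ldots\cap f^{-N+1}(U_{x_N})$ have diameter at
most $C\theta^N$.
\end{enumerate}
\end{theor}

To apply Theorem~\ref{th_sync} we need an initial labeling and a ball contracted by it.

\textbf{The initial labeling.} Let $z_1,\ldots,z_d$ be the preimages of $y$, listed with
multiplicity. For a unit vector $t$ of the ambient Euclidean space put
\[
\sep(y)=\min_{i\neq j}|z_i-z_j|,\qquad \gap_t(y)=\min_{i\neq j}|\langle t,z_i-z_j\rangle|,\qquad
q_t(y)=\min\{\gap_t(y),\dist(y,CV)\}.
\]
These functions of $y$ are continuous and semialgebraic.

\begin{lemma}\label{lem_gap}
There are a unit vector $t$ and $\alpha>0$ such that $\int q_t^{-\alpha}d\mu<\infty$.
\end{lemma}
\begin{proof}
The function $\sep$ vanishes exactly on $CV$. By the \L ojasiewicz inequality it is bounded below
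by a positive multiple of a power of $\dist(\cdot,CV)$. So (F4) shows that $\sep^{-\alpha}$ and
$\dist(\cdot,CV)^{-\alpha}$ are integrable for some $\alpha\in(0,1)$. The average of
$|\langle t,z\rangle|^{-\alpha}$ over the unit sphere is a finite constant times $|z|^{-\alpha}$.
Hence the average of $\gap_t(y)^{-\alpha}$ is at most a constant times $\sep(y)^{-\alpha}$. By
Fubini's theorem almost every $t$ is suitable.
\end{proof}

Fix such $t$ and $\alpha$, and write $q=q_t$. The set $Z=\{q=0\}$ is closed, semialgebraic and
null. For $y\notin Z$ we list the preimages of $y$ as $\phi_0(y),\ldots,\phi_{d-1}(y)$ in
increasing order of $\langle t,\cdot\rangle$. The maps $\phi_x$ are holomorphic on
$\Pk\setminus Z$.

The next proposition adapts the construction of inverse branches from \cite{FLM,Lyu,BD2,DS}. We
need in addition that the branches respect the labels, and that the number of branches lost at each
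step is exponentially small, so we give the proof.

\begin{prop}\label{prop_ball}
There are a neighborhood $D$ of a point $y_0\in J$, a persistent set $\W$ and $\lambda\in(0,1)$
such that for every $v\in\W$ the map $\phi_v$ is defined on $D$ and
$\diam\phi_v(D)\leq\lambda^{|v|}$.
\end{prop}
\begin{proof}
Put $\lambda=\delta^{-1/4}$. By (\ref{eq_bal}) and Lemma~\ref{lem_gap} the function
\[
\sum_{m\geq0}\lambda^{\alpha m/4}\,d^{-m}\sum_{v\in X^m}q(\phi_v(y))^{-\alpha}
\]
is integrable. Choose $y_0\in J$ outside the grand orbit of $Z$ at which it is finite. Then
\begin{equation}\label{eq_loss1}
d^{-m}\bigl|\{v\in X^m:\ q(\phi_v(y_0))<\lambda^{m/2}\}\bigr|\leq C\lambda^{\alpha m/4}.
\end{equation}
Fix holomorphic coordinates centered at $y_0$, and let $\ball_s$ be the coordinate ball of radius
$s$. We shall choose a large integer $m_0$ and then a small $r>0$. Below, $C$ denotes constants
independent of $m$, $m_0$ and $r$. Put $r_m=r(1+1/m)$.

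For a holomorphic map $\psi:\ball_{r_m}\to\Pk$ put
$e(\psi)=r^{2-2k}\int_{\ball_{r_m}}\|D\psi\|^2$. Let $\omega$ be the Fubini--Study form. The
positive closed current $(f^{m+1})_*\omega$ has mass $\delta^{(k-1)(m+1)}$. By Lelong's
monotonicity formula its mass in $\ball_{2r}$ is at most $Cr^{2k-2}\delta^{(k-1)m}$. It dominates
the sum of the forms $\psi^*\omega$ over all holomorphic inverse branches $\psi$ of $f^{m+1}$ on
$\ball_{r_m}$. Therefore $\sum_\psi e(\psi)\leq Cd^m\delta^{-m}$, and
\begin{equation}\label{eq_loss2}
d^{-m}\bigl|\{\psi:\ e(\psi)>\delta^{-3m/4}\}\bigr|\leq C\lambda^m.
\end{equation}

We construct $\W$ by induction, so that for $v\in\W\cap X^m$, $m\geq m_0$, the map $\phi_v$ is
defined and holomorphic on $\ball_{r_m}$, with image of diameter at most $\lambda^m$. Include in
$\W$ all words of length at most $m_0$. Since $Z$ is closed and misses the grand orbit of $y_0$, we
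can take $r$ so small that the corresponding maps are holomorphic on $\ball_{2r}$ and have images
of diameter at most $\lambda^{m_0}$.

Let $v\in\W\cap X^m$, $m\geq m_0$, and suppose that $q(\phi_v(y_0))\geq\lambda^{m/2}$. Then
$\phi_v(\ball_{r_m})$ misses $CV$. Hence $\phi_v$ has $d$ holomorphic lifts $\psi_x$ under $f$,
numbered so that $\psi_x(y_0)=\phi_{vx}(y_0)$. Suppose also that $e(\psi_x)\leq\delta^{-3m/4}$ for
all $x$. Since $f$ has finite fibers and $\Pk$ is compact, connected sets with small image under
$f$ are uniformly small. So for large $m_0$ each set $\psi_x(\ball_{r_m})$ lies in one of finitely
many fixed charts of bounded distortion. The mean value inequality on balls of radius
$r_m-r_{m+1}\geq r/(2m^2)$ gives $\|D\psi_x\|^2\leq Cm^{4k}r^{-2}e(\psi_x)$ on $\ball_{r_{m+1}}$.
Thus, for large $m_0$,
\[
\diam\psi_x(\ball_{r_{m+1}})\leq Cm^{2k}\delta^{-3m/8}\leq\lambda^{m+1}<\tfrac12\lambda^{m/2}.
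\]
The numbers $\langle t,\psi_x(y_0)\rangle$ differ from each other by at least $\lambda^{m/2}$.
Therefore the functions $\langle t,\psi_x\rangle$ remain strictly ordered on $\ball_{r_{m+1}}$, and
$\psi_x=\phi_{vx}$ on this ball. In this case we include all the words $vx$ in $\W$. If one of our
two assumptions on $v$ fails, we include none of them.

By (\ref{eq_loss1}) and (\ref{eq_loss2}) the exit time of $\W$ satisfies
$\mu_u(\tau=m+1)\leq C\lambda^{\alpha m/4}+C\lambda^m$, and $\tau>m_0$. For large $m_0$ the sum of
these bounds over $m\geq m_0$ is less than one. So $\W$ is persistent, and we can take
$D=\ball_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main}]
Let $B\subset D$ be an open metric ball centered at $y_0$. The measure of such a ball is a monotone
function of its radius, and we choose a radius at which this function has a finite derivative.
Then $\mu(\partial B)=0$. Let $Y$ be the complement in $J$ of the grand orbit of
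$Z\cup\partial B$. It is a completely invariant $G_\delta$ set of full measure, and $(Y,f,\mu)$ is
as in Section~\ref{sec_sync}. The set $B\cap Y$ has thin boundary by the choice of the radius, and
it is contracted by Proposition~\ref{prop_ball}. By (F2) every point of $Y\setminus\mathcal{E}$
belongs to $f^n(B\cap Y)$ for all large $n$. Hence $\mu(f^n(B\cap Y))\to1$, and
Theorem~\ref{th_sync} applies.

For a sufficiently large $R$ the rule in item~1 of that theorem defines $\rho_z$ for all $z$ in the
open semialgebraic set
\[
V=\Pk\setminus\bigcup_{0\leq i,j\leq R}f^{-j}\bigl(f^i(Z\cup\partial B)\bigr)\supset Y.
\]
The function $z\mapsto\rho_z$ is locally constant and semialgebraic on $V$. Put
\[
U_x=\{\phi_{\rho_z(x)}(z):z\in V\}.
\]
These sets are open, disjoint and semialgebraic, and $f$ maps each of them biholomorphically onto
$V$. Their itinerary map coincides with $\iota'$ on $Y$. This proves the first statement.

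Suppose that $\mathcal{E}\cap J=\emptyset$. By (F3) there are $p\geq1$ and an open set
$O\subset B$ meeting $J$ such that $O\subset f^p(O)$. The open sets $f^{jp}(O)$ increase with $j$,
and they cover $J$ by (F2). By compactness $f^n(B)\supset J$ for some $n$, and so
$f^n(B\cap Y)=Y$. Item~2 now follows from item~3 of Theorem~\ref{th_sync}, because $Y$ is dense
in~$J$.

Let $\Omega$ be the set of sequences $\ldots x_2x_1$ such that $\diam T'_{x_N\ldots x_1}\to0$. It
is a $G_\delta$ set, and it has full measure by the Borel--Cantelli lemma. The same is true of the
set $\Omega_1$ of sequences whose grand orbit lies in $\Omega$. The map $\iota'$ is continuous on
$Y$, so $Y_1=(\iota')^{-1}(\Omega_1)$ is a completely invariant $G_\delta$ set of full measure.
Since the tiles containing a point of $Y_1$ shrink to this point, $\iota'$ is injective on $Y_1$
and has a continuous inverse. The set $\iota'(Y_1)$ is completely invariant and has full measure.
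It is a $G_\delta$ set because it is completely metrizable. Both sets are dense, since the measures
have full support in $J$ and in $\xmo$.
\end{proof}

\section{Continuous codings of limit spaces}\label{sec_lim}

We first recall the definitions from \cite{Nek}.

\textbf{Contracting actions.} A faithful action of a group $G$ on $X^*$ is \textit{self-similar} if
for all $g\in G$ and $v\in X^*$ there is $g|_v\in G$ such that $g(vu)=g(v)g|_v(u)$ for all $u$. It
is \textit{contracting} if there is a finite set $\nucl\subset G$ that contains $g|_v$ for every
$g$ and all sufficiently long $v$. The least such set, the \textit{nucleus}, contains $1$ and is
closed under inversion and under taking restrictions $g\mapsto g|_v$.

\textbf{Limit spaces.} Sequences $\ldots y_2y_1$ and $\ldots y'_2y'_1$ are \textit{equivalent} if
there are elements $h_j$, $j\geq0$, from a finite subset of $G$ such that
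\begin{equation}\label{eq_equiv}
h_j(y_j)=y'_j\quad\mbox{ and }\quad h_j|_{y_j}=h_{j-1}\quad\mbox{ for all } j\geq1.
\end{equation}
These elements necessarily belong to $\nucl$. The \textit{limit space} $\lims$ is the quotient of
$\xmo$ by this relation; it is compact and metrizable. Let $\pi:\xmo\to\lims$ be the quotient map.
The shift induces a map $\si$ of $\lims$, and $\muls=\pi_*\mu_u$ is the \textit{self-similar
measure} of \cite{BK}.

The map $\pi$ may have several points in almost every fiber. We replace it by another map.

\begin{theor}\label{th_lim}
For every contracting self-similar action $(G,X^*)$ there is a continuous surjection
$\pi':\xmo\to\lims$ such that $\pi'\circ\sigma=\si\circ\pi'$, $\pi'_*\mu_u=\muls$, and
$\muls$-almost every point has exactly one preimage. In particular, $\pi'$ is a finitary
isomorphism of the Bernoulli shift with $(\lims,\si,\muls)$.
\end{theor}

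In this case the marker is a word whose image reveals the restriction of an element of the
nucleus.

\begin{lemma}\label{lem_word}
For every sufficiently large $L$ there is a word $w\in X^L$ such that for all $g,h\in\nucl$
\begin{itemize}
\item[(a)] $g(w)=h(w)$ implies $g|_w=h|_w$;
\item[(b)] no suffix of $g(w)$ of length $j$, where $L/2\leq j<L$, is a prefix of $h(w)$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $w$ at random. The element $h^{-1}g$ has finitely many restrictions, and each nontrivial one
moves a word of bounded length. So the probability that $h^{-1}g$ fixes $w$ and has a nontrivial
restriction at $w$ tends to zero. This gives (a). For (b), note that the letter number $i+L-j$ of
$g(w)$ is uniformly distributed given the preceding letters of $w$, and these letters determine the
letter number $i$ of $h(w)$. Thus (b) fails with probability at most $|\nucl|^2Ld^{-L/2}$.
\end{proof}

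For such a word put $W=\{g(w):g\in\nucl\}$, and define $c:X^L\to\nucl$ by
\begin{equation}\label{eq_c}
c(g(w))=g|_w\ \mbox{ for } g\in\nucl,\qquad c(v)=1\ \mbox{ for } v\notin W.
\end{equation}
This is well defined by (a), and $c(w)=1$.

\begin{proof}[Proof of Theorem~\ref{th_lim}]
Call a set $F\subset G$ \textit{invariant} if $h\cdot g|_y\in F$ for all $g\in F$, $y\in X$ and
$h\in\nucl$. Every power of $\nucl$ is contained in a finite invariant set, which itself lies in a
power of $\nucl$. Indeed, choose $p$ such that the restrictions of the elements of $\nucl^2$ at
words of length $p$ lie in $\nucl$. Then $p$ of the above operations send $\nucl^{2b}$ into
$\nucl^{p+b}$, which is contained in $\nucl^{2b}$ when $b\geq p$. Choose finite invariant sets
$F_0\supset\nucl$ and $F\supset F_0\nucl$. Choose $R$ such that $g|_v\in\nucl$ for all $g\in F$ and
$v\in X^R$. Finally, take $L$ and $w$ as in Lemma~\ref{lem_word}, with
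\begin{equation}\label{eq_L}
2(R+2L)\,|\nucl|\,d^{-L/2}<1.
\end{equation}

Consider the graph $\Gamma$ with the vertex set $X^L\times F$. For every vertex $(v,g)$ and every
\textit{input} letter $y$ there is an edge with the \textit{output} letter $x=g(y)$ that ends in
\[
(v',\ c(v')^{-1}g|_y),\qquad\mbox{where $v'$ consists of the last $L$ letters of $vx$}.
\]
Let $\Gamma_0$ be the subgraph on $X^L\times F_0$. At every vertex each letter occurs exactly once
as the input, and exactly once as the output, of an outgoing edge. By compactness every element of
$\xmo$ is the input of a left-infinite path in $\Gamma_0$, and is also the output of such a path.

Suppose that two left-infinite paths have the same output, and let $g_j$ and $g'_j$ be the group
coordinates of their vertices. The first coordinates of the vertices coincide, so the elements
$h_j=(g'_j)^{-1}g_j$ satisfy (\ref{eq_equiv}) for the two inputs. Hence we can define
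$\pi'(\xi)=\pi(\eta)$, where $\eta$ is the input of any path in $\Gamma_0$ with output $\xi$. This
map is surjective and intertwines $\sigma$ with $\si$. It is continuous because the space of paths
is compact. Moreover,
\begin{equation}\label{eq_path}
\mbox{if $\pi'(\xi)=\pi(\eta)$, then some path in $\Gamma$ has input $\eta$ and output $\xi$.}
\end{equation}
To see this, take a path in $\Gamma_0$ with output $\xi$, input $\eta'$ and group coordinates
$g_j$. Replace $g_j$ by $g_jh_j\in F$, where $h_j\in\nucl$ are the elements from (\ref{eq_equiv})
for $\eta$ and $\eta'$.

Let us show that any two vertices of $\Gamma$ are sent to a common vertex by some input word. We
try the word $uwu'$, where $u\in X^{L+R}$ and $u'\in X^L$ are random. Follow one of the two
vertices, and call a moment a \textit{hit} if the last $L$ output letters form a word of $W$. At
other moments the group coordinate is simply replaced by its restriction.

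The output letters produced while reading $u$ are independent and uniform. So the probability of a
hit during the last $R$ letters of $u$ is at most $R|\nucl|d^{-L}$. If there is no such hit, we
begin to read $w$ with a group coordinate $g\in\nucl$. Suppose that the next hit occurs after $j<L$
letters of $w$. By (b) we have $j<L/2$, and the last $L-j$ output letters produced by $u$ form a
prefix of a word of $W$. This has probability at most $L|\nucl|d^{-L/2}$. Otherwise the output
produced by $w$ is $g(w)$, and by (\ref{eq_c}) the group coordinate becomes $1$. Suppose that the
next hit occurs after $j\leq L$ letters of $u'$. By (b) we have $j>L/2$, and these $j$ letters form
a suffix of a word of $W$. This also has probability at most $L|\nucl|d^{-L/2}$. In the remaining
case we arrive at the vertex $(u',1)$. By (\ref{eq_L}), with positive probability this happens for
both initial vertices.

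Merging the vertices two at a time, we obtain an input word that sends all vertices to a single
one. In the terminology of \cite{BK}, the graph $\Gamma$ has measure number one. Almost every
$\eta=\ldots y_2y_1$ contains this word infinitely often, and then $\eta$ is the input of a unique
path. Let $\xi(\eta)=\ldots x_2x_1$ be its output. By (\ref{eq_path}) it is the only
$\pi'$-preimage of $\pi(\eta)$. Finally, $x_j=g_j(y_j)$, where $g_j$ and
$x_{j+1},x_{j+2},\ldots$ are determined by $y_{j+1},y_{j+2},\ldots$. Hence $\xi(\eta)$ has
distribution $\mu_u$, and $\pi'_*\mu_u=\pi_*\mu_u=\muls$.
\end{proof}

\section{Applications and Examples}\label{sec_appl}

\textbf{Almost topological classification.} Let us say that two rational functions are
\textit{almost topologically conjugate} if they are conjugate by a measure-preserving homeomorphism
between completely invariant dense $G_\delta$ subsets of their Julia sets that have full measure.

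\begin{cor}
Two rational functions of degree at least two are almost topologically conjugate if and only if
they have the same degree.
\end{cor}
\begin{proof}
The entropy $\log d$ is an invariant. Conversely, intersect the two subsets of $\xmo$ given by
Theorem~\ref{th_main}, and compose one itinerary map with the inverse of the other.
\end{proof}

For example, a quadratic polynomial with a Cremer point, a quadratic polynomial with a Cantor Julia
set, and a quadratic rational function whose Julia set is the sphere are all almost topologically
conjugate to the doubling map of the circle.

\vspace{0.3cm}\noindent\textbf{Walsh bases.} Let $f$ be as in Section~\ref{sec_rat}, and let $\chi$
be the function equal to $e^{2\pi ix/d}$ on $U_x$. Pulling back the characters of the compact group
$\xmo$, we get from Theorem~\ref{th_main} the following statement.

\begin{cor}
The products $\prod_{j\geq0}(\chi\circ f^j)^{a_j}$, where $0\leq a_j<d$ and almost all $a_j$ are
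zero, form an orthonormal basis of $L^2(\mu)$ consisting of semialgebraic step functions.
\end{cor}

\vspace{0.3cm}\noindent\textbf{The open set condition.} A contracting action satisfies the
\textit{open set condition} if every element of the nucleus has a trivial restriction. A function
$c$ from the alphabet to $G$ defines a new self-similar action, with the same action on letters and
with the restrictions $c(g(x))^{-1}g|_x\,c(x)$. This is the change of cocycle considered in
\cite{BK}. The new action is conjugate to the old one, is contracting, and has the same limit
dynamical system \cite{Nek}.

\begin{cor}\label{cor_osc}
Let $(G,X^*)$ be a contracting action. For every sufficiently large $L$ the action of $G$ over the
alphabet $X^L$ satisfies the open set condition after a change of cocycle.
\end{cor}
\begin{proof}
Use the function (\ref{eq_c}), with $d^L>2|\nucl|$. For every $g\in G$ there is $v\in X^L$ such
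that neither $v$ nor $g(v)$ belongs to $W$. The new restriction of $g$ at $v$ is then $g|_v$.
Repeating this step, we find a new restriction of $g$ that lies in $\nucl$. The new restriction of
an element $h\in\nucl$ at the letter $w$ is $c(h(w))^{-1}h|_w\,c(w)=1$.
\end{proof}

\vspace{0.3cm}\noindent\textbf{Expanding integer matrices.} Let $A$ be an expanding $n\times n$
integer matrix. The limit dynamical system of the associated action of $\Z^n$ is the endomorphism
of the torus $\R^n/\Z^n$ given by $A$, and $\muls$ is the Lebesgue measure \cite{BK}. A.~Potiopa
found a $4\times4$ matrix for which every standard digit set gives a self-affine tile of measure
greater than one (see \cite{LW}). For this matrix no change of cocycle gives the open set
condition, so the iterate in Corollary~\ref{cor_osc} cannot be omitted. Nevertheless, by
Theorem~\ref{th_lim} this endomorphism, like every expanding endomorphism of a torus, is a
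continuous almost everywhere one-to-one factor of the full shift on $|\det A|$ letters.

\end{document}
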